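\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{freethm}{Theorem~\ref{freethm}}
\newtheorem*{genthm}{Theorem~\ref{genthm}}
\newtheorem*{rfcor}{Corollary~\ref{rfcor}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Nil}{{\mathcal N}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\preceq}{\preccurlyeq}
\DeclareMathOperator{\area}{Area}

\begin{document}

\title[Higher-rank Stallings--Bieri groups]{The Dehn functions of higher-rank Stallings--Bieri groups}
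\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Carter--Forester isoperimetric inequality to kernels of maps from products of groups onto $\Z^r$, for every $r$. For free factors we find the Dehn function exactly, apart from a logarithm when there are five factors. We also prove Bridson's conjecture that finitely presented residually free groups have polynomially bounded Dehn function.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that each of the finitely presented groups $G_1,\dotsc,G_n$ comes with a surjection $\phi_i\colon G_i\to\Z^r$, where $n\geq3$ and $r\geq1$. The sum of these maps is a \emph{height function}
\[ \phi\colon G=G_1\times\dotsm\times G_n\to\Z^r, \]
and its kernel $K$ is finitely presented. With $r=1$ and free factors of rank two, $K$ is a Stallings--Bieri group. For free factors and arbitrary $r$ we call $K$ a \emph{higher-rank Stallings--Bieri group}.

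Our subject is the Dehn function $\delta_K$. Dison, Elder, Riley, and Young \cite{DERY} found it to be quadratic for Stallings' group. Carter and Forester \cite{CF} then showed that a bound $N^\alpha$, $\alpha\geq2$, passes from three simply connected cube complexes with admissible real-valued height functions to the zero level set in their product. Hence all Stallings--Bieri groups have quadratic Dehn function. The Dehn functions of all Bestvina--Brady groups have since been classified \cite{CGM}.

Less is known for $r>1$. Dison \cite{Dison} gave polynomial bounds for free factors. Kropholler and Llosa Isenrich \cite{KL} recast the Carter--Forester theorem for groups and extended it to $\Z^r$ under splitting hypotheses on the $\phi_i$. For free factors, these hypotheses force $n$ to grow with $r$. The best results for free factors are due to Ascari, Bertolotti, Italiano, Llosa Isenrich, and Migliorini. They proved that $\delta_K$ is quadratic if $r\leq n-2$ and quartic if $(n,r)=(3,2)$ \cite{ABILM2}, and that in general it is at most $N^9$, $N^5$, and $N^4$ for $n=3$, $n=4$, and $n\geq5$ respectively \cite{ABILM1}. They asked whether $r\geq n-1$ always forces a superquadratic Dehn function \cite[Question 1]{ABILM2}. We show that it does for four factors, and that it never does for six or more.

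\begin{freethm}
Suppose that the groups $G_i$ are free.
\begin{enumerate}
\item If $n\geq6$, or if $r\leq n-2$, then $\delta_K\simeq N^2$.
\item If $n=5$ and $r\geq4$ then $N^2\preceq\delta_K\preceq N^2\log N$.
\item If $n=4$ and $r\geq3$ then $\delta_K\simeq N^3$.
\item If $n=3$ and $r\geq2$ then $\delta_K\simeq N^4$.
\end{enumerate}
\end{freethm}

Write $D_{n,r}$ for the upper bound in this theorem. From it we derive a bound for arbitrary factors, with no splitting hypothesis and no restriction on $r$.

\begin{genthm}
Suppose that each $G_i$ has Dehn function $\preceq f$, where $f$ is non-decreasing and $f(N)\geq N^2$. Then
\[ \delta_G\ \preceq\ \delta_K\ \preceq\
\begin{cases} f\log f & n\geq6,\\ f\log^2 f & n=5,\\ f^{3/2} & n=4,\\ f^2 & n=3.\end{cases} \]
If $r<n$ then moreover $\delta_K\preceq f+D_{n,r}$. In particular, $\delta_K\simeq\delta_G$ whenever $r\leq n-2$.
\end{genthm}

For $n=3$ and $r=1$ the last sentence is the group form of the Carter--Forester theorem, with $N^\alpha$ replaced by any Dehn function, and without the logarithm or the superadditivity hypothesis of \cite{KL}. The two theorems also show that five is the least number of factors for which the exponent $\alpha$ is preserved in every rank. We have not determined whether the logarithms in either theorem are necessary.

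One of our tools applies beyond abelian quotients. It settles a conjecture of Bridson, also raised as a question by Dison \cite{Dison}; see \cite[Section 1.2]{ABILM1}.

\begin{rfcor}
Every finitely presented residually free group, and in particular every finitely presented subgroup of a direct product of free groups, has polynomially bounded Dehn function.
\end{rfcor}

The degree must depend on the group, by Llosa Isenrich and Tessera \cite{LT}.

\subsection*{Methods}
Carter and Forester cancel changes in height by moving along a line in another factor. In rank $r$ this uses $r$ factors. We use two: a line cancels one coordinate of the height, and a mirror image of the path cancels the rest. The mirror image has smaller rank, so induction applies. Moving it between factors adapts a device of Ol'shanskii and Sapir \cite{OS} for central products. As in \cite{CF,KL,ABILM2}, loops are reduced to triangles following Gromov \cite[5.A$_3''$]{Gromov}. Our bookkeeping with sequences of words is modeled on Cornulier and Tessera \cite{CT}.

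With three factors we push an ambient filling into the kernel, in the spirit of \cite{ABDDY,ABILM1}, using a $3$--coloring to decide which factor moves. With four factors the lower bound comes from a central extension, as in \cite{BMS}. The upper bound rests on the Rescaling Lemma (\ref{rescale}), which hides the fine structure of a long loop in new generators of height zero. It combines Young's scaled relators \cite{Young} with the loop subdivision of \cite[5.F]{Gromov} and \cite{Papasoglu}. The same lemma proves Bridson's conjecture. To pass from free to arbitrary factors we cut van Kampen diagrams by a variant of the separator argument of Lipton and Tarjan \cite{LipT}.

\section{Preliminaries}

\subsection*{Dehn functions}
Given a presentation, a word is \emph{null} if it represents $1$. Its \emph{area} is the least number of faces in a van Kampen diagram for it, and $\delta(N)$ is the largest area of a null word of length at most $N$. We write $f\preceq g$ if $f(N)\leq Cg(CN+C)+CN+C$ for some $C$, and $f\simeq g$ if also $g\preceq f$. Up to $\simeq$, the Dehn function of a finitely presented group is a commensurability invariant. It does not increase on passing to a retract, and it is at least quadratic if the group contains $\Z^2$. For a product of two or more infinite groups $G_i$ it is $N^2+\max_i\delta_{G_i}$. See \cite{Bridson} for background.

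We write $[x,y]=xyx^{-1}y^{-1}$, and $|g|$ for word length. The letter $C$ denotes a constant that depends only on the groups and their presentations, and may change from line to line. For $u\in G_i$, the element of the product with $u$ in coordinate $i$ and $1$ elsewhere is $u^{(i)}$.

A subgroup of $G_1\times\dotsm\times G_n$, $n\geq2$, \emph{virtually surjects to pairs} if its image in each $G_i\times G_j$ has finite index. The kernels in the introduction have this property.

\begin{theorem}[{\cite[Theorem E and Proposition 3.2]{BHMS}}]\label{vsp}
If the $G_i$ are finitely presented and $K$ virtually surjects to pairs, then $K$ is finitely presented, each projection $K\to G_i$ has finitely generated kernel, and $K$ contains a term of the lower central series of a finite-index subgroup of each $G_i$.
\end{theorem}

\subsection*{Sequences of words}
Let $D(x)$ be one of $x^2$, $x^2\log(x+2)$, $x^3$, $x^4$. Then $D(x)/x^2$ is non-decreasing and $D(2x)\leq16D(x)$.

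Fix a finite presentation of a group $K$. Let $\Gamma$ be the group of all sequences $(w_t)_{t\geq1}$ in the free group on its generators, modulo the normal subgroup of sequences of null words of area $O(D(t))$. There is an evaluation map $\Gamma\to K^\N$. For a finitely generated group $Q$, let $Q^*$ be the group of sequences $(q_t)$ in $Q$ with $|q_t|=O(t)$. An identity that holds in $\Gamma$ for all such sequences gives a uniform area bound $CD(t)$ for inputs of length at most $t$, as one sees by taking the worst input for each $t$.

\begin{lemma}\label{lift}
If $Q$ is finitely presented and $\delta_Q\preceq D$, then every homomorphism $\theta\colon Q\to K$ induces a homomorphism $\theta\colon Q^*\to\Gamma$, compatibly with homomorphisms between such groups $Q$. If $\theta\colon F\to K$ and $\theta'\colon F'\to K$ have commuting images, with $F,F'$ free of finite rank, then $\theta(u)$ and $\theta'(v)$ commute in $\Gamma$. If also $F=F'$, then $\theta(u)\theta'(u)=(\theta\theta')(u)$ in $\Gamma$, where $\theta\theta'$ is the pointwise product.
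\end{lemma}

\begin{proof}
Choose words for the images of the generators of $Q$, and substitute them into words of length $O(t)$ for the $q_t$. Changing the first choice costs area $O(t)$, and changing the second costs $O(D(t))$. This proves the first assertion. For the others take $Q=F\times F'$.
\end{proof}

\begin{lemma}[Gromov]\label{gromov}
Let each $g\in K$ be represented by a word $\nu(g)$, with $\nu(1)$ empty. If $\nu(g)\nu(g')\nu(gg')^{-1}$ has area at most $CD(t)$ whenever $|g|,|g'|\leq t$, then $\delta_K\preceq D$. The hypothesis holds if all the sequences $\nu(g)$, $g\in K^*$, lie in a subgroup of $\Gamma$ on which evaluation is injective.
\end{lemma}

\begin{proof}
Let $m(t)$ be the largest area of $w\,\nu(g)^{-1}$, where $w$ has length at most $t$ and represents $g$. Cutting $w$ in half gives $m(2t)\leq2m(t)+CD(t)$. Since $D(2t)\geq4D(t)$, we get $m=O(D)$. Under the last condition, the triangle words evaluate to $1$ and so are trivial in $\Gamma$.
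\end{proof}

\subsection*{Products of free groups}
A free group of finite rank mapping onto $\Z^r$ has a basis consisting of letters $a_1,\dotsc,a_r$ that map to the standard basis, together with letters of height zero. The kernel for factors of different ranks is a retract of the kernel for $n$ copies of the largest factor, compatibly with the ambient products. So for upper bounds on area and distortion we may take $G=F^n$.

Let $A_l\leq F$ be generated by $a_1,\dotsc,a_l$ and the letters of height zero. Put
\[ K_l=K\cap A_l^n,\qquad T_l=K\cap\langle a_l\rangle^n\cong\Z^{n-1},\qquad B_l=\ker\bigl(A_l\to A_{l-1}\times\langle a_l\rangle\bigr). \]
For $l\geq1$, each $g\in K_l$ has a unique expression
\begin{equation}\label{normal}
g=u_1^{(1)}\dotsm u_n^{(n)}\,g'\,\tau,\qquad u_i\in B_l,\quad g'\in K_{l-1},\quad\tau\in T_l.
\end{equation}
Here $g'$ is obtained by deleting $a_l$, and $\tau$ by deleting all other letters. So each term has length at most $C|g|$ in $F^n$.

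Let $i,j,k$ be distinct. For a letter $x$, put $x_{ij}=x^{(i)}(x^{-1})^{(j)}$ if $x$ is one of the $a_l$, and $x_{ij}=x^{(i)}$ otherwise. Define
\[ \mu_{ij}\colon F\to K,\qquad \theta^l_{ijk}\colon A_l\to K \]
by $x\mapsto x_{ij}$, except that $\theta^l_{ijk}$ sends $a_l$ to $(a_l)_{ik}$. (There is no exception when $l=0$.) Note that $\theta^l_{ijk}(u)=u^{(i)}$ for $u\in B_l$, and that coordinate $k$ of $\theta^l_{ijk}$ takes values in $\langle a_l\rangle$.

\begin{lemma}\label{gen}
Let $n\geq3$. There is a finite list $\theta_1,\dotsc,\theta_m$ of maps $\theta^l_{ijk}$ such that every $g\in K$ equals $\theta_1(v_1)\dotsm\theta_m(v_m)$ with $|v_s|\leq C|g|_{F^n}$. In particular, the $x_{ij}$ generate $K$, and $K$ is undistorted.
\end{lemma}

\begin{proof}
This is clear for $K_0=A_0^n$. In \eqref{normal}, each $u_i^{(i)}$ is a value of some $\theta^l_{ijk}$, and $\tau$ is a product of powers of $(a_l)_{12},\dotsc,(a_l)_{1n}$. Induct on $l$.
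\end{proof}

\section{The rescaling lemma}\label{sec:rescale}

\subsection*{Graded subgroups}
Let $F_1,\dotsc,F_n$ be free groups with finite bases, and fix $c\geq1$. Let $\Nil_i$ be the real Mal'cev completion of $F_i/\gamma_{c+1}F_i$. The image of the natural map $\pi\colon\prod F_i\to\Nil=\prod\Nil_i$ is a cocompact lattice. For each integer $\lambda\geq1$ there is an automorphism $\rho_\lambda$ of $\Nil$ with $\rho_\lambda\pi(a)=\pi(a^\lambda)$ for every basis letter $a$. It scales a left-invariant Carnot--Carath\'eodory metric by $\lambda$.

\begin{definition}
A subgroup $P\leq\prod F_i$ is \emph{graded} if $P=\pi^{-1}(H)$, where $H\leq\Nil$ is a closed connected subgroup that is preserved by every $\rho_\lambda$, maps onto each $\Nil_i\times\Nil_j$, and contains $\pi(P)$ cocompactly.
\end{definition}

A graded subgroup contains each $\gamma_{c+1}F_i$ and has cocompact image in $\Nil_i\times\Nil_j$, so it virtually surjects to pairs.

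For a set $E$, let $F_i[E]$ be the free product of $F_i$ with the free group on $E$. Extend $\pi$ to $\prod F_i[E]$ by killing $E$, and let $P[E]$ be the preimage of $H$. Fix a countably infinite set $Z$ and write $\hat P=P[Z]$. Distances $d$ will be measured in the ambient products.

\begin{lemma}\label{pres}
The group $\hat P$ has a presentation with finitely many generators and relators up to permutations of $Z$.
\end{lemma}

\begin{proof}
The group $P$ acts on $F_1\sqcup\dotsm\sqcup F_n$ through its coordinates. For $\omega\in F_i$ and $z\in Z$ put $z_\omega=(\omega z\omega^{-1})^{(i)}$. These elements form a basis of $\ker(F_i[Z]\to F_i)$, and $\hat P$ is the semidirect product of the product of these kernels with $P$. So $\hat P$ is obtained from $P$ by adding the generators $z_\omega$ and the relations $gz_\omega g^{-1}=z_{g\omega}$ for $g\in P$, and $[z_\omega,z'_{\omega'}]=1$ for $\omega,\omega'$ in different factors.

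Keep just one $\omega$ from each orbit. It then suffices to require that $z_\omega$ commute with generators of the stabilizer of $\omega$, and to keep one pair $(\omega,\omega')$ from each orbit of pairs. There are finitely many orbits of both kinds. By Theorem \ref{vsp}, the stabilizers are finitely generated and $P$ is finitely presented.
\end{proof}

It follows that the null words of length at most $M$ in this presentation have bounded area. Likewise, the elements of $\hat P$ of ambient length at most $M$ have bounded word length.

\begin{lemma}[Rescaling Lemma]\label{rescale}
Let $P$ be graded and let $E$ be finite. There is a constant $C$ such that for each integer $\lambda\geq1$ there are a homomorphism $\psi\colon\prod F_i[Z]\to\prod F_i[E]$ and a map $g\mapsto\hat g$ from $P[E]$ to $\hat P$ satisfying:
\begin{enumerate}
\item $\psi(a)=a^\lambda$ for every basis letter $a$ of every $F_i$, the map $\psi$ is $C\lambda$--Lipschitz, and $\psi(\hat P)\subset P[E]$;
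\item $d(\psi(\hat g),g)\leq C\lambda$;
\item $d(\hat g,\hat g')\leq Cd(g,g')/\lambda+C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work first in one factor. Call $x\in F_i[E]$ a \emph{node} if $\lambda$ divides $|x|$. The \emph{parent} of a node $y\neq1$ is its prefix of length $|y|-\lambda$. The sublattice $\rho_\lambda\pi(F_i)$ is $C\lambda$--dense in $\Nil_i$, and the word metric on $\pi(F_i)$ is quasi-isometric to the metric of $\Nil_i$. So for each node $x$ there is an element $x^\circ$ with $d(x,x^\circ)\leq C\lambda$ and $\pi(x^\circ)\in\rho_\lambda\pi(F_i)$. Take $1^\circ=1$.

Let $y$ have parent $x$, and put $e=(x^\circ)^{-1}y^\circ$. Then $|e|\leq C\lambda$, so $\rho_\lambda^{-1}\pi(e)$ lies in a bounded subset of $\pi(F_i)$. It therefore equals $\pi(v)$ for some $v\in F_i$ with $|v|\leq C$. Assign to $y$ a letter $z\in Z$ of its own, and put $\psi(z)=\psi(v)^{-1}e$, where $\psi$ is given on $F_i$ by (1). This element has length at most $C\lambda$ and lies in $\ker\pi$. Send unused letters to $1$. Then $\pi\psi=\rho_\lambda\pi$, and (1) holds.

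Define $\tilde1=1$ and $\tilde y=\tilde xvz$ inductively, so that $\psi(\tilde y)=y^\circ$. For arbitrary $u\in F_i[E]$ put $\tilde u=\tilde x$, where $x$ is the longest node that is a prefix of $u$. If $d(u,u')\leq\lambda$, then each of the two nodes is equal to, or is a child of, the node of the longest common prefix of $u$ and $u'$. Hence $d(\tilde u,\tilde u')\leq C$. Applied in each coordinate, $g\mapsto\tilde g$ satisfies (2) and (3).

Finally, if $g\in P[E]$ then $\pi(\tilde g)=\rho_\lambda^{-1}\pi\psi(\tilde g)$ is within $C$ of $\rho_\lambda^{-1}\pi(g)\in H$, and so within $C$ of $\pi(P)$. Multiplying $\tilde g$ on the right by an element of bounded length gives $\hat g\in\hat P$.
\end{proof}

\section{Filling disks in kernels with free factors}

\begin{theorem}\label{freethm}
Suppose that the groups $G_i$ are free.
\begin{enumerate}
\item If $n\geq6$, or if $r\leq n-2$, then $\delta_K\simeq N^2$.
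\item If $n=5$ and $r\geq4$ then $N^2\preceq\delta_K\preceq N^2\log N$.
\item If $n=4$ and $r\geq3$ then $\delta_K\simeq N^3$.
\item If $n=3$ and $r\geq2$ then $\delta_K\simeq N^4$.
\end{enumerate}
\end{theorem}

\begin{corollary}
A finitely presented subgroup of a product of three free groups has linear, quadratic, or quartic Dehn function.
\end{corollary}

\begin{proof}
Such a group is commensurable with a product of free groups or with one of the kernels having $n=3$; see \cite[Section 4.3]{ABILM1}.
\end{proof}

We take two facts from earlier work: $\delta_K\simeq N^2$ when $r\leq n-2$ (\cite[Corollary 4.3]{CF} and \cite[Theorem B]{ABILM2}), and $\delta_K\simeq N^4$ for the kernel of $F_2^3\to\Z^2$ \cite[Theorem A]{ABILM2}. In the lemmas below, $G=F^n$ and $K$ is generated by the $x_{ij}$.

\subsection*{Five or more factors}
Let $n\geq5$, and take $D(t)=t^2$ if $n\geq6$ and $D(t)=t^2\log(t+2)$ if $n=5$. Write $b=a_r$ and $\theta_{ijk}=\theta^r_{ijk}$. Let $B^*$ be the group of sequences in $F^*$ with entries in $B_r$.

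\begin{lemma}\label{indep}
For $u\in B^*$, the element $\sigma_i(u)=\theta_{ijk}(u)$ of $\Gamma$ is independent of $j$ and $k$. This holds with $D(t)=t^2$ even when $n=5$.
\end{lemma}

\begin{proof}
Let $\mu'_{ij}$ be $\mu_{ij}$ preceded by deletion of $b$, and let $\mu''_{ij}$ be $\mu_{ij}$ preceded by deletion of all other letters. Both send $u$ to $1$ in $\Gamma$. With all indices in each equation distinct, we have equalities of homomorphisms $F\to K$:
\[ \theta_{ijk}\,\mu''_{kk'}=\theta_{ijk'},\qquad \theta_{ijk}\,\mu'_{mj'}=\theta_{ij'k}\,\mu'_{mj}. \]
In each product the two maps have commuting images. By Lemma \ref{lift}, the first equation lets us change $k$ and the second lets us change $j$.
\end{proof}

\begin{lemma}\label{commute}
If $u\in B^*$, $v\in A_l^*$, and $i\notin\{i',j',k'\}$, then $\sigma_i(u)$ commutes with $\theta^l_{i'j'k'}(v)$ in $\Gamma$.
\end{lemma}

\begin{proof}
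Renumber so that $i=1$ and $(i',j',k')=(3,4,5)$. Put $X=\theta_{125}$ and $Y=\theta^l_{345}$. If $l=r$ or $l=0$ then $X$ and $Y$ have commuting images. If $n\geq6$ then $\theta_{126}$ and $Y$ have commuting images. In these cases Lemmas \ref{lift} and \ref{indep} finish the proof.

There remains the case $n=5$ and $0<l<r$. Put $a=a_l$. For any $u\in F$ and $v\in A_l$, let $p$ be the exponent sum of $b$ in $u$ and $q$ that of $a$ in $v$. For $w$ in the commutator subgroup of $\langle a,b\rangle$, regard $\sigma_5(w)$ as the word $\theta_{543}(w)$. We claim that the relations
\begin{equation}\label{conj}
\begin{aligned}
X(u)\,\sigma_5(w)\,X(u)^{-1}&=\sigma_5(b^{-p}wb^p),\\
Y(v)\,\sigma_5(w)\,Y(v)^{-1}&=\sigma_5(a^{-q}wa^q)
\end{aligned}
\end{equation}
have area $O(t^2)$ when $u,v,w$ have length $O(t)$. Apply Lemma \ref{lift} with $D(t)=t^2$. We have $X(u)=\theta_{543}(b^{-p})\,\theta_{123}(u)$, and $\theta_{123}$ commutes with $\theta_{543}$. This gives the first relation. We also have $Y(v)=\theta_{512}(a^{-q})\,\theta^l_{341}(v)$, and $\theta^l_{341}$ commutes with the restriction of $\theta_{512}$ to $\langle a,b\rangle$. With Lemma \ref{indep}, this gives the second.

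Now consider the relation
\[ [X(u),Y(v)]=\sigma_5([b^{-p},a^{-q}]), \]
which holds in $K$. Let $m(t)$ be its largest area over $|u|,|v|\leq t$. Cut $u$ and $v$ in half, and expand both sides using
\[ [xx',y]=x[x',y]x^{-1}[x,y],\qquad [x,yy']=[x,y]\,y[x,y']y^{-1}. \]
The two expansions are matched by four instances of the relation, one for each pair of halves, and a bounded number of relations \eqref{conj}. Thus $m(2t)\leq4m(t)+Ct^2$, and $m=O(D)$. For $u\in B_r$ we have $p=0$, so the right side of the relation is the empty word.
\end{proof}

\begin{lemma}\label{five}
If $n\geq5$ then $\delta_K\preceq D$.
\end{lemma}

\begin{proof}
We induct on $r$, starting from the product of free groups $K_0$. By induction and Lemma \ref{lift}, $K_{r-1}^*$ and $T_r^*$ embed in $\Gamma$. By Lemma \ref{commute}, the subgroups $\sigma_i(B^*)$ commute with one another. Let $\Sigma$ be their product.

Let $I$ be a set of one or two indices, and fix $j\notin I$. Then $K_{r-1}^*$ is generated by
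\begin{equation}\label{gens}
\mu_{ij}(A_{r-1}^*)\ \ (i\in I)\qquad\text{and}\qquad\theta^l_{i'j'k'}(A_l^*)\ \ (l<r,\ \ i',j',k'\notin I).
\end{equation}
Indeed, the first subgroups clear the coordinates in $I$, and Lemma \ref{gen} applies to the remaining factors, of which there are at least three.

Take $I=\{i\}$. The second subgroups in \eqref{gens} centralize $\sigma_i(B^*)$, by Lemma \ref{commute}. The first lies in $\theta_{ijk}(F^*)$, and so normalizes $\sigma_i(B^*)$. The same is true of the sequences of powers $b_{ik}^p$, which generate $T_r^*$ as $k$ varies. Hence $K_{r-1}^*$ and $T_r^*$ normalize $\Sigma$.

Next take $I=\{i,k\}$. The sequence $b_{ik}^p$ centralizes the second subgroups in \eqref{gens}, by Lemma \ref{lift}. For $v\in A_{r-1}^*$ we have
\[ [\mu_{ij}(v),b_{ik}^p]=\sigma_i([v,b^p]),\qquad[\mu_{kj}(v),b_{ik}^p]=\sigma_k([v,b^{-p}]). \]
So $K_{r-1}^*$ and $T_r^*$ commute modulo $\Sigma$, and $\Sigma K_{r-1}^*T_r^*$ is a subgroup of $\Gamma$. Evaluation is injective on it, by uniqueness in \eqref{normal}. Define $\nu(g)$ from \eqref{normal}, using the words $\theta_{ijk}(u_i)$ and shortest words for $g'$ in $K_{r-1}$ and $\tau$ in $T_r$. Lemma \ref{gromov} now applies.
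\end{proof}

\subsection*{Four factors}
We begin with the lower bound.

\begin{lemma}\label{lower}
If $n=4$ and $F$ has basis $a,b,c$ mapping to the standard basis of $\Z^3$, then $N^3\preceq\delta_K$.
\end{lemma}

\begin{proof}
Give $\R^3\times\R^3$ the group law $(h,y)(h',y')=(h+h',\,y+y'+h\times h')$. In its fourth power, let $L\cong\R^{21}$ be the subgroup defined by $h_1+h_2+h_3+h_4=0$. Sending $a,b,c$ to $(e_1,0),(e_2,0),(e_3,0)$ in each coordinate defines a homomorphism $K\to L$.

The $\R^3$--valued forms $\xi_i=dh_i$ and $\beta_i=dy_i-h_i\times dh_i$ are left-invariant, and hence so is
\[ \omega=\sum_{p=1}^3\Bigl((\beta_1^p-\beta_2^p)\wedge(\xi_3^p-\xi_4^p)+(\beta_3^p-\beta_4^p)\wedge(\xi_1^p-\xi_2^p)\Bigr). \]
The expression $\langle\xi,\eta,\zeta\rangle=\sum\varepsilon_{pqs}\,\xi^p\wedge\eta^q\wedge\zeta^s$ is symmetric in its three arguments. So on $L$,
\begin{align*}
-d\omega&=\langle\xi_1+\xi_2,\ \xi_1-\xi_2,\ \xi_3-\xi_4\rangle+\langle\xi_3+\xi_4,\ \xi_3-\xi_4,\ \xi_1-\xi_2\rangle\\
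&=\langle\xi_1+\xi_2+\xi_3+\xi_4,\ \xi_1-\xi_2,\ \xi_3-\xi_4\rangle=0.
\end{align*}
Choose a path in $L$ for each generator of $K$. A null word $w$ then traces a loop, and we let $I(w)$ be the integral of $\omega$ over any disk that it bounds. The function $I$ is additive and conjugation-invariant, so $|I(w)|\leq C\area(w)$.

Take $U=[a_{12}^N,b_{13}^N]$ and $V=c_{34}^N$. Since $U$ represents $[a^N,b^N]^{(1)}$, the word $w=[U,V]$ is null, and it has length $10N$. Replacing the path of $U$ by another with the same endpoints alters the loop by two translates of one loop, oppositely oriented. This does not change the integral, and the same holds for $V$. So we may integrate over the square
\[ y_1=2N^2s\,e_3,\qquad h_3=-h_4=Nt\,e_3\qquad(0\leq s,t\leq1), \]
with all other coordinates zero. There $\omega=4N^3\,ds\wedge dt$, and so $|I(w)|=4N^3$.
\end{proof}

For the upper bound, let $n=4$, let $F^\circ=\langle a_1,\dotsc,a_r\rangle$, and put $P=K\cap(F^\circ)^4$. This subgroup is graded, with nilpotency class $1$, and $K=P[E]$ where $E$ is the set of letters of height zero. Below, $a,b,c$ range over the basis of $F^\circ$.

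\begin{lemma}\label{scaled}
Given a null word in the generators $a_{ij}$ of $P$, the word obtained by replacing each $a_{ij}$ with $a_{ij}^t$ has area $O(t^3)$.
\end{lemma}

\begin{proof}
Form $\Gamma$ for $P$ with $D(t)=t^3$. Let $\Lambda\leq\Gamma$ be generated by the sequences $\mathbf a_{ij}=(a_{ij}^t)$. We must show that the map $\Lambda\to P$ given by evaluation at $t=1$ is injective. Since the kernel with $n=4$ and $r\leq2$ has quadratic Dehn function, every relation of $P$ involving at most two letters of $F^\circ$ holds in $\Lambda$. We use this freely. In particular, $y_i(a,b)=[\mathbf a_{ij},\mathbf b_{ik}]$ does not depend on the choice of distinct $j,k\neq i$.

Let $\Lambda_i$ be the centralizer in $\Lambda$ of all the $\mathbf c_{kl}$ with $k,l\neq i$. We claim that $y_i(a,b)\in\Lambda_i$. By symmetry it suffices to consider $y_1(a,b)$ and $\mathbf c_{34}$. Put
\[ U_p=[a_{12}^p,b_{13}^t],\qquad y=[a_{12},b_{13}],\qquad W=(y\,b_{12})^t\,b_{12}^{-t}. \]
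These words represent $[a^p,b^t]^{(1)}$, $[a,b]^{(1)}$, and $[a,b^t]^{(1)}$. For $0\leq p<t$, the relation $U_{p+1}=a_{12}U_pa_{12}^{-1}W$ involves two letters and has length $O(t)$, so it has area $O(t^2)$. Thus, at a cost of $O(t^3)$, the word $U_t$ becomes a product of $O(t^2)$ copies of $a_{12}^{\pm1}$, $b_{12}^{\pm1}$, and $y$. Each of these commutes with $c_{34}^t$ at a cost of $O(t)$. This proves the claim.

If $x\in\Lambda_i$, then the conjugate of $x$ by $\mathbf a_{ij}^{\pm1}$ does not depend on $j$, since $\mathbf a_{ij'}^{\pm1}=\mathbf a_{ij}^{\pm1}\mathbf a_{jj'}^{\pm1}$. Choosing $j\notin\{i,k,l\}$ shows that this conjugate commutes with $\mathbf c_{kl}$. So $\Lambda_i$ is normal, and $\Lambda$ acts on it through the $i$th coordinate map $\Lambda\to F^\circ$.

Now fix $b=a_r$. This coordinate map has a section $\theta$ given by $b\mapsto\mathbf b_{ik}$ and $a\mapsto\mathbf a_{ij}$ for $a\neq b$. By the previous paragraph, the normal closure $\Sigma_i$ in $\Lambda$ of the elements $y_i(a,b)=\theta([a,b])$ is $\theta(B_r\cap F^\circ)$. So $\Sigma_i$ maps injectively into $B_r^{(i)}$. Let $\Lambda'$ be generated by the $\mathbf a_{ij}$ with $a\neq b$, and $\Lambda''$ by the $\mathbf b_{ij}$. The two-letter relations show that these subgroups commute modulo $\Sigma_1\dotsm\Sigma_4$. Hence $\Lambda=\Sigma_1\dotsm\Sigma_4\Lambda'\Lambda''$. Both $\Lambda'$ and $\Lambda''$ inject into $P$, by induction on $r$. Uniqueness in \eqref{normal} shows that $\Lambda$ does too.
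\end{proof}

Since $P$ maps onto each pair of factors, the presentation of $\hat P$ in Lemma \ref{pres} is obtained from one for $P$ by adding generators $z^{(i)}$ and the \emph{new relators}
\[ [z^{(i)},a_{kl}]\quad(k,l\neq i),\qquad[z^{(i)},z'^{(j)}]\quad(i\neq j). \]
The \emph{weight} of a null word is the least number of faces labeled by new relators in a diagram for it. Extend the substitution $\mu_{ij}$ to $F^\circ[Z]$ by $z\mapsto z^{(i)}$.

\begin{lemma}\label{weight}
A null word of length $M$ in $\hat P$ has weight at most $CM^2$.
\end{lemma}

\begin{proof}
Suppose first that the generators $z^{(i)}$ occur for only one $i$. The word is freely equal to $\bigl(\prod_sp_s\,y_s^{(i)}p_s^{-1}\bigr)p$, where $y_s\in Z^{\pm1}$, the $p_s$ are words of length at most $M$ in the generators of $P$, and $p$ is null in $P$. Let $v_s$ be the $i$th coordinate of $p_s$, and fix $j\neq i$. By Lemma \ref{gen} for the other three factors, $\mu_{ij}(v_s)^{-1}p_s$ equals in $P$ a word of length at most $CM$ in the $a_{kl}$ with $k,l\neq i$. So each $p_s$ can be replaced by $\mu_{ij}(v_s)$ using weight at most $CM$. The product becomes $\mu_{ij}\bigl(\prod_sv_sy_sv_s^{-1}\bigr)$. This is freely trivial, because the argument of $\mu_{ij}$ is the $i$th coordinate of a null word.

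In general, write $g\in\hat P$ as $u_1^{(1)}\dotsm u_4^{(4)}p$, with $u_i\in\ker(F^\circ[Z]\to F^\circ)$ and $p\in P$. Let $\nu(g)$ be $\mu_{12}(u_1)\mu_{21}(u_2)\mu_{31}(u_3)\mu_{41}(u_4)$ followed by a shortest word for $p$. If $|g|,|g'|\leq M$, then $\nu(g)\nu(g')$ is converted to $\nu(gg')$ by relations of $P$, free reductions, and a bounded number of the following moves on words of length at most $CM$:
\begin{itemize}
\item pass a word of $P$ across $\mu_{ij}(u)$, conjugating $u$ by its $i$th coordinate;
\item change $j$ in $\mu_{ij}(u)$;
\item commute $\mu_{ij}(u)$ with $\mu_{kl}(u')$, where $i,j,k,l$ are distinct.
\end{itemize}
Each has weight at most $CM^2$: the first two by the special case, and the third letter by letter. The proof of Lemma \ref{gromov} applies to weight as it does to area.
\end{proof}

\begin{lemma}\label{four}
If $n=4$ then $\delta_K\preceq N^3$.
\end{lemma}

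\begin{proof}
Let $w$ be a null word of length at most $M\lambda$. Cut it into $M$ pieces of length at most $\lambda$, with endpoints $g_0,\dotsc,g_M=g_0$, and apply Lemma \ref{rescale}. Consecutive $\hat g_s$ are at bounded distance, so they lie on a loop $\hat w$ in $\hat P$ of length at most $CM$. By Lemma \ref{weight}, $\hat w$ has a diagram with at most $CM^2$ new faces. The number of other faces can be bounded in terms of $M$, since there are finitely many such loops up to translation and permutations of $Z$.

Apply $\psi$ to this diagram, replacing $a_{ij}$ by $a_{ij}^\lambda$ and $z^{(i)}$ by a shortest word for $\psi(z^{(i)})$. As $K$ is undistorted, each new face becomes a loop of length at most $C\lambda$. Each other face becomes a loop of area at most $C\lambda^3$, by Lemma \ref{scaled}. Joining each $g_s$ to $\psi(\hat g_s)$ divides the annulus between $w$ and $\psi(\hat w)$ into $M$ loops of length at most $C\lambda$. Thus there are an integer $C_0$ and a function $\eta$ such that
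\[ \delta_K(M\lambda)\ \leq\ C_0M^2\,\delta_K(C_0\lambda)+\eta(M)\lambda^3 \]
for all positive integers $M$ and $\lambda$. Take $L=2C_0^3$, $M=C_0L$, and $\lambda=L^k$. The numbers $x_k=\delta_K(C_0L^k)/L^{3k}$ satisfy $x_{k+1}\leq x_k/2+\eta(M)$, and so they are bounded.
\end{proof}

\subsection*{Three factors}
Here we can write down a filling directly.

\begin{lemma}\label{three}
If $n=3$ then $\delta_K\preceq N^4$.
\end{lemma}

\begin{proof}
Let a null word $w$ visit the elements $1=g_0,g_1,\dotsc,g_N=1$. For a lattice point $v=(s,t)$ of the square $[0,N]^2$, define $g(v)\in F^3$ by truncating each reduced coordinate of $g_s$ to at most $t$ letters. The top side reads $w$, and the other sides are constant. Triangulate the square using the diagonals from $(s,t)$ to $(s+1,t+1)$, and give $v$ the color $s+t$ modulo $3$. Every triangle has all three colors, and adjacent vertices have labels at bounded distance.

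The height $q(v)=\phi(g(v))$ has norm at most $3N$. So if $v$ has color $i$, there is a sequence $\gamma_v(0),\dotsc,\gamma_v(N)$ in $F$, with steps of bounded length, such that
\[ \gamma_v(0)=g(v)_i,\qquad\phi_i(\gamma_v(k))=\phi_i(g(v)_i)-\tfrac kN\,q(v)+O(1). \]
On the boundary $q(v)=0$, and there we take $\gamma_v$ constant.

Subdivide each triangle $v_1v_2v_3$, where $v_i$ has color $i$, into $N^2$ small triangles. Give the point with barycentric coordinates $(k_1,k_2,k_3)/N$ the label
\[ \bigl(\gamma_{v_1}(k_1),\ \gamma_{v_2}(k_2),\ \gamma_{v_3}(k_3)\bigr). \]
The vectors $q(v_1)$, $q(v_2)$, $q(v_3)$, and $\sum_i\phi_i(g(v_i)_i)$ agree up to $O(1)$, and $k_1+k_2+k_3=N$. So this label has bounded height. A point shared by several large triangles receives labels at bounded distance from one another; keep any one of them.

Move each label a bounded distance into $K$. Along a boundary edge $vv'$ the labels are near $g(v)$ and $g(v')$, so we can do this in such a way that the boundary reads $w$. Joining adjacent labels by shortest words fills $w$ with $2N^4$ loops of bounded length.
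\end{proof}

\begin{proof}[Proof of Theorem \ref{freethm}]
The upper bounds are Lemmas \ref{five}, \ref{four}, and \ref{three}, together with the quoted case $r\leq n-2$. The group $K$ contains $\Z^2$, so $N^2\preceq\delta_K$. Deleting letters retracts $K$ onto the group of Lemma \ref{lower} in case (3), and onto the kernel of $F_2^3\to\Z^2$ in case (4).
\end{proof}

\section{Filling disks in kernels with arbitrary factors}

\begin{theorem}\label{genthm}
Suppose that each $G_i$ has Dehn function $\preceq f$, where $f$ is non-decreasing and $f(N)\geq N^2$. Then
\[ \delta_G\ \preceq\ \delta_K\ \preceq\
\begin{cases} f\log f & n\geq6,\\ f\log^2 f & n=5,\\ f^{3/2} & n=4,\\ f^2 & n=3.\end{cases} \]
If $r<n$ then moreover $\delta_K\preceq f+D_{n,r}$. In particular, $\delta_K\simeq\delta_G$ whenever $r\leq n-2$.
\end{theorem}

Put $D=D_{n,r}$, reading $N^2\log N$ as $N^2\log(N+2)$. Choose finite presentations $G_i=F_i/R_i$ with relators of length at most $3$. Let $\tilde K\leq\prod F_i$ be the preimage of $K$. It is undistorted and has Dehn function $\preceq D$. For $u\in R_i$, let $\nu(u)$ be a shortest word for $u^{(i)}$ in the generators of $\tilde K$; its length is at most $C|u|$. Since $\tilde K$ maps onto each $F_i$, we can present $K$ by adding to a presentation of $\tilde K$ the words $\nu(u)$ for the defining relators $u$ of the $G_i$. Write $\kappa(u)$ for the area of $\nu(u)$ in $K$.

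\subsection*{Cutting diagrams}
For a van Kampen diagram $\Delta$ over $G_i$, let $\kappa(\Delta)$ be the largest value of $\kappa$ on a boundary word of $\Delta$. Let $Y$ be a connected subgraph containing $\partial\Delta$, with $|Y|$ edges. A \emph{region} of $Y$ is a component of $\Delta\setminus Y$. Cutting along $Y$ turns each region into a diagram homeomorphic to a disk.

\begin{lemma}\label{glue}
We have $\kappa(\Delta)\leq CD(|Y|)+\sum_U\kappa(U)$, where $U$ runs over the regions of $Y$.
\end{lemma}

\begin{proof}
Puncture each region, and join each puncture to a corner of its region. These arcs and a spanning tree of $Y$ form a tree. The loop around this tree is homotopic to $\partial\Delta$ in the punctured plane. So the boundary word $u$ is freely equal to $v_0u_1v_1\dotsm u_kv_k$, where the $u_j$ are boundary words of the regions and $v_0\dotsm v_k$ is the freely trivial word read around the spanning tree. Fix a section $\mu\colon F_i\to\tilde K$ of the projection. The words $\nu(u)$ and $\mu(v_0)\nu(u_1)\mu(v_1)\dotsm\nu(u_k)\mu(v_k)$ are equal in $\tilde K$ and have length at most $C|Y|$. The second has area at most $\sum\kappa(u_j)$ in $K$.
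\end{proof}

\begin{lemma}\label{cut}
There is a constant $C_1$ such that if $\Delta$ is homeomorphic to a disk and has $A\geq2$ faces and perimeter $\ell$, then one of the following holds.
\begin{enumerate}
\item The endpoints of some simple edge path of length at most $\ell/100$ divide $\partial\Delta$ into two arcs of length at least $\ell/5$.
\item There is a connected subgraph $Y\supset\partial\Delta$ each of whose regions has at most $A-|Y|^2/C_1$ faces.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (1) fails. The \emph{depth} of a vertex is its distance from $\partial\Delta$. Form a spanning tree from all but one of the boundary edges and, for each interior vertex, an edge to a vertex of smaller depth. The other interior edges are dual to a tree on the $A$ faces with valence at most $3$. One of them, $e$, splits that tree into parts of size at least $(A-1)/3\geq A/6$. Let $\gamma$ consist of $e$ and the paths in the spanning tree from its endpoints to $\partial\Delta$. Each region of $\partial\Delta\cup\gamma$ has at most $5A/6$ faces.

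For $t\geq1$, let $\Delta_t$ be the connected graph spanned by the vertices of depth at most $t$. Let $U_t$ be the region of $\Delta_t$ containing the interior of $e$, and let $S_t$ be its frontier, a connected graph. (Both are empty if $e\subset\Delta_t$.) Each face in $U_t$ has a vertex of depth greater than $t$, and has at most three sides. So all its vertices have depth at least $t$, and those of $S_t$ have depth exactly $t$.

Let $t\geq1$ be least such that $|S_t|\leq t$, and put
\[ Y=\partial\Delta\cup S_t\cup(\gamma\cap\Delta_t). \]
Then $Y$ is connected, $|Y|\leq\ell+3t+1$, and $\gamma\subset Y\cup U_t$. Thus every region of $Y$ other than $U_t$ has at most $5A/6$ faces. If $m\geq1$ is the number of faces outside $U_t$, then every region has at most $A-m/6$ faces. It remains to show that $(\ell+t)^2\leq Cm$.

For $1\leq s<t$ the graphs $S_s$ are disjoint, have more than $s$ edges, and miss the closure of $U_t$. Counting their edges gives $m\geq t^2/6$, which suffices if $\ell\leq1000t$. Otherwise, divide $\partial\Delta$ into consecutive arcs $I_1,\dotsc,I_4$ of length at least $\ell/5$. Opposite arcs are more than $\ell/100$ apart, as (1) fails. For each integer $0\leq s\leq\ell/100$, the vertices at distance $s$ from $I_1$ separate $I_1$ from $I_3$. Since faces have at most three sides, the graph they span contains a path from $I_2$ to $I_4$. We obtain at least $\ell/100$ disjoint paths, each with more than $\ell/100$ edges. At most $t+1\leq\ell/500$ of them meet $S_t$, and the rest miss the closure of $U_t$. Hence $3m\geq(\ell/125)(\ell/100)$.
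\end{proof}

\begin{proof}[Proof of Theorem \ref{genthm}]
Projecting a diagram for $\nu(u)$ to $G_i$ shows that $\area_{G_i}(u)\leq C\kappa(u)$. So $\delta_{G_i}\preceq\delta_K$. Since $K$ contains $\Z^2$, it follows that $\delta_G\preceq\delta_K$.

A null word of length $N$ in $K$ represents an element $(u_1,\dotsc,u_n)$ of $\tilde K$ with $u_i\in R_i$ and $|u_i|\leq CN$. Its area is at most $CD(N)+\sum\kappa(u_i)$. So we need only bound $\kappa$ on each $R_i$.

Suppose that $r<n$. Choose elements of heights $-e_1,\dotsc,-e_r$ in $r$ different factors other than $F_i$. Cancelling height by powers of these elements defines a homomorphism $F_i\to\tilde K$ that sends each $u\in R_i$ to $u^{(i)}$, and so descends to $G_i\to K$. Hence $\kappa(u)\leq CD(|u|)+C\area_{G_i}(u)$, and $\delta_K\preceq f+D$.

For general $r$, put $\Psi(A)=\sum_{k=1}^AD(\sqrt k)/k^2$. We claim that there are constants $C_2,C_3$ such that
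\begin{equation}\label{potential}
\kappa(\Delta)\ \leq\ C_2D(\ell)+C_3A\Psi(A)
\end{equation}
for every diagram homeomorphic to a disk with $A$ faces and perimeter $\ell$. We induct on $(A,\ell)$ lexicographically. The case $A=1$ holds for large $C_2$.

In case (1) of Lemma \ref{cut}, let $Y$ be the union of $\partial\Delta$ and the path. The regions lie on the two sides of the path, so their perimeters satisfy
\[ \textstyle\sum\ell_j^2\leq(0.81^2+0.21^2)\ell^2\leq0.71\ell^2. \]
Thus $\sum D(\ell_j)\leq0.71D(\ell)$, and Lemma \ref{glue} gives \eqref{potential} provided $C_2$ is large.

In case (2), put $m=\lceil|Y|^2/C_1\rceil$. The regions have total perimeter at most $2|Y|$, so
\[ \kappa(\Delta)\leq CD(|Y|)+C_2D(2|Y|)+C_3A\Psi(A-m). \]
Since $D(\sqrt k)/k$ is non-decreasing,
\[ A\bigl(\Psi(A)-\Psi(A-m)\bigr)\ \geq\sum_{k=A-m+1}^A\frac{D(\sqrt k)}k\ \geq\ \sum_{k=1}^m\frac{D(\sqrt k)}k\ \geq\ \frac{D(|Y|)}C. \]
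This gives \eqref{potential} provided $C_3$ is large compared with $C_2$.

An arbitrary diagram is reduced to disks by Lemma \ref{glue} with $Y=\partial\Delta$. Therefore $\delta_K\preceq D+f\,\Psi(\lceil f\rceil)$. For $n\geq6$, $n=5$, $n=4$, and $n=3$, the function $\Psi(A)$ is $O(\log A)$, $O(\log^2A)$, $O(\sqrt A)$, and $O(A)$ respectively. The term $D$ is absorbed because $f(N)\geq N^2$.
\end{proof}

\section{Residually free groups}

We now allow $K$ to be any subgroup that virtually surjects to pairs.

\begin{theorem}\label{polythm}
Let $G_1,\dotsc,G_n$ be finitely presented groups with polynomially bounded Dehn functions. If $K\leq G_1\times\dotsm\times G_n$ virtually surjects to pairs, then $K$ has polynomially bounded Dehn function.
\end{theorem}

\begin{corollary}\label{rfcor}
Every finitely presented residually free group, and in particular every finitely presented subgroup of a direct product of free groups, has polynomially bounded Dehn function.
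\end{corollary}

\begin{proof}
By \cite[Theorem B]{BHMS}, such a group is a limit group or embeds in a product of limit groups so as to virtually surject to pairs. Limit groups are CAT(0) \cite{AB}, so their Dehn functions are at most quadratic.
\end{proof}

\begin{lemma}\label{gradedpoly}
A graded subgroup $P$ has polynomially bounded Dehn function.
\end{lemma}

\begin{proof}
Let $X_t$ be the simplicial complex whose simplices are the subsets of $P$ of ambient diameter at most $t$. There are an integer $C_0$ and a function $\eta\geq1$ such that, for all positive integers $M$ and $\lambda$:
\begin{enumerate}
\item points of $P$ at ambient distance at most $M\lambda$ are joined in $X_{C_0\lambda}$ by a path with at most $\eta(M)$ edges;
\item a loop in $X_\lambda$ with at most $M$ edges has area at most $\eta(M)$ in $X_{C_0\lambda}$.
\end{enumerate}
To see this, apply Lemma \ref{rescale} with $E$ empty. In (1), the images of the two points are joined in $\hat P$ by a word whose length is bounded in terms of $M$. In (2), the images of the vertices lie on a loop of length at most $CM$ in $\hat P$, whose area is bounded in terms of $M$. Now apply $\psi$. By Lemma \ref{pres}, each edge and face goes to a set of diameter at most $C\lambda$, with $C$ independent of $M$. Joining each $g$ to $\psi(\hat g)$ adds two edges in (1), and at most $CM$ triangles in (2), all of diameter at most $C\lambda$.

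Enlarge $C_0$ so that the generators of $P$ have ambient length at most $C_0$. A null word of length $N$ is then a loop in $X_{C_0}$. Let $A_k$ be its area in $X_{C_0^22^k}$. Coning to a vertex shows that $A_k\leq N$ once $2^k\geq N$. Given a filling in $X_{C_0^22^{k+1}}$, use (1) to replace each edge longer than $C_0$ by a path in $X_{C_02^k}$ with at most $\eta(2C_0^2)$ edges. Then use (2), with $\lambda=C_02^k$, to refill each triangle. We obtain $A_k\leq BA_{k+1}$, where $B=\eta(3\eta(2C_0^2))$. Hence $A_0\leq NB^{\lceil\log_2N\rceil}$. Since $X_{C_0^2}$ has finitely many $P$--orbits of triangles, the word has area at most $C(A_0+N)$ in $P$.
\end{proof}

In a finitely generated nilpotent group, the Dehn function \cite{GHR} and the distortion of every subgroup \cite{Osin} are polynomially bounded. The next lemma is a routine consequence.

\begin{lemma}\label{distort}
Let $F_1,\dotsc,F_n$ be free of finite rank. If $L\leq\prod F_i$ contains each $\gamma_{c+1}F_i$ and has finite-index image in each $F_i$, then $L$ is finitely generated and at most polynomially distorted.
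\end{lemma}

\begin{proof}
Let $Q_i$ be the image of $L$ in $F_i$. Choose a finite subset of $L$ containing lifts of a basis of each $Q_i$, lifts of generators of $L/\prod\gamma_{c+1}F_i$, and the elements $u^{(i)}$ for defining relators $u$ of the nilpotent groups $Q_i/\gamma_{c+1}F_i$. Let $g\in L$. Multiplying by a word in this subset of length polynomial in $|g|$, we may assume that $g\in\prod\gamma_{c+1}F_i$. Each coordinate is then a product of polynomially many conjugates of relators, by elements of $Q_i$ of polynomial length. Lift the conjugating elements to $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polythm}]
By Theorem \ref{vsp}, after passing to finite-index subgroups we may assume that $K$ contains each $\gamma_{c+1}G_i$, for some $c\geq1$, and maps onto each $G_i$. Let $\mathfrak m_i$ be the rational Mal'cev Lie algebra of $G_i/\gamma_{c+1}G_i$. Let $\mathfrak k\leq\bigoplus\mathfrak m_i$ be that of the image of $K$. It maps onto each $\mathfrak m_i\oplus\mathfrak m_j$.

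Choose a finite generating set of $G_i$ whose logarithms span $\mathfrak m_i$ \emph{as a vector space}, and let $F_i$ be free on this set. Let $L\leq\prod F_i$ be the preimage of $K$. We first find a graded subgroup that is virtually contained in $L$.

Let $\mathfrak n_i$ be the rational Lie algebra of $F_i/\gamma_{c+1}F_i$, and let $V_i\subset\mathfrak n_i$ be the span of the logarithms of the basis letters. The natural map $p\colon\bigoplus\mathfrak n_i\to\bigoplus\mathfrak m_i$ takes $V_i$ onto $\mathfrak m_i$. Put
\[ W=p^{-1}(\mathfrak k)\cap\textstyle\bigoplus V_i. \]
Then $W$ maps onto each $V_i\oplus V_j$: given $(v_i,v_j)$, choose an element of $\mathfrak k$ with coordinates $p(v_i)$ and $p(v_j)$, and lift its other coordinates to the $V_k$. So the subalgebra $\mathfrak h$ generated by $W$ maps onto each $\mathfrak n_i\oplus\mathfrak n_j$. It is rational and is preserved by the dilations, so it defines a graded subgroup $P$. Since $\mathfrak h$ lies in $p^{-1}(\mathfrak k)$, which is the Lie algebra of $\pi(L)$, the group $L_0=P\cap L$ has finite index in $P$. By Lemma \ref{gradedpoly}, its Dehn function is polynomially bounded.

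Since $L_0$ contains $\prod\gamma_{c+1}F_i$, there is a chain $L_0\lhd L_1\lhd\dotsm\lhd L_m=L$ with cyclic quotients. A polynomial bound passes from $L_j$ to $L_{j+1}$ if the quotient is finite. Otherwise $L_{j+1}=L_j\rtimes\langle s\rangle$. For a generator $x$ of $L_j$, let $x_k$ be a shortest word in $L_j$ for $s^kxs^{-k}$. By Lemma \ref{distort}, its length is polynomially bounded in $|k|$. Applying $|x_k|$ relators turns $sx_ks^{-1}x_{k+1}^{-1}$ into a null word of $L_j$ of polynomial length. So this word has polynomial area, and hence so does $s^kxs^{-k}x_k^{-1}$. A null word of length $N$ in $L_{j+1}$ is freely a product of at most $N$ words $s^kx^{\pm1}s^{-k}$ with $|k|\leq N$. At polynomial cost it therefore becomes a null word of polynomial length in $L_j$. By induction, $\delta_L$ is polynomially bounded.

The last step parallels the reduction in \cite[Theorem B]{ABILM1}. Present $K$ by adding to a presentation of $L$ words for the defining relators of the $G_i$. A null word $w$ in $K$ represents an element $(u_1,\dotsc,u_n)$ of $L$ with $u_i$ null in $G_i$. Each $u_i$ is a product of polynomially many conjugates of relators, by elements of polynomial length. Lifting these elements to $L$ gives a word $w'$ that equals $w$ in $L$, has polynomial length, and has polynomial area in $K$. The bound on $\delta_L$ then applies to $w^{-1}w'$.
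\end{proof}

\end{document}
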